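\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\fa}{\mathfrak a}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bc}{\mathbf c}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Bernstein's inequality in arbitrary rank]{Bernstein's inequality in arbitrary rank: pointwise estimates for Jacobi polynomials, Dunkl kernels and spherical functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the size of the nonsymmetric Jacobi polynomials and of the Dunkl kernel on every Weyl group orbit, for every root system and all nonnegative multiplicities. The estimates are two-sided, and uniform in both the point and the spectral parameter. They imply the pointwise bound conjectured by Y.~Zhang for the spherical functions of all symmetric spaces of compact type. We also prove the corresponding global upper bound for all tempered spherical functions of every real semisimple group, and a Bernstein inequality for root systems whose constant is polynomial in the multiplicities.
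\end{abstract}

\maketitle

\section{Introduction}

Bernstein's inequality, together with the trivial bound, says that the Legendre polynomials satisfy
\[
|P_n(\cos x)|\le C(1+n|\sin x|)^{-1/2}.
\]
Motivated by bounds for spherical functions and matrix coefficients, Haagerup and Schlichtkrull \cite{HS} proved a Bernstein inequality for Jacobi polynomials that is uniform in the parameters. The optimal dependence on the parameters, conjectured in \cite{NEM}, has now been established by Bai and Li \cite{BL}.

These results concern rank one. In higher rank the point and the spectral parameter can both approach several walls at unrelated rates, and stationary phase degenerates. This paper treats all such configurations.

\subsection{Results}

Let $\fa$ be a Euclidean space of dimension $r$, and write $\alpha(x)=\langle\alpha,x\rangle$. Let $R$ be a root system spanning $\fa$, possibly nonreduced. It has positive roots $R_+$, open chamber $\fa_+$ and reflection group $W$. Let $k:R\to[0,\infty)$ be $W$-invariant, and put $\rho=\frac12\sum_{\alpha>0}k_\alpha\alpha$. We consider three geometries:
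\[
\begin{array}{lll}
\text{flat:}&X=\fa,&\sigma(t)=t,\\
\text{compact:}&X=\fa/2\pi Q^\vee,&\sigma(t)=2\sin(t/2),\\
\text{noncompact:}&X=\fa,&\sigma(t)=2\sinh(t/2).
\end{array}
\]
In the last two, $R$ is crystallographic, and $Q$, $Q^\vee$, $P$ are its root, coroot and weight lattices. Set
\begin{gather*}
\delta(x)=\prod_{\alpha>0}|\sigma(\alpha(x))|^{2k_\alpha},\qquad
v(\lambda)=\prod_{\alpha>0}(1+|\alpha(\lambda)|)^{k_\alpha},\\
M(x,\lambda)=\sum_{w\in W}\prod_{\alpha>0}\bigl(1+|\sigma(\alpha(x))\,\alpha(w\lambda)|\bigr)^{-k_\alpha}.
\end{gather*}
The size of a function $f$ on the orbit of $x$ is
\[
[f](x)=\Bigl(\sum_{w\in W}|f(wx)|^2\Bigr)^{1/2}.
\]
In the theorems, the constants implicit in $\lesssim$ and $\asymp$ depend only on $R$ and $k$.

In the compact geometry, let $E_\lambda$ ($\lambda\in P$) and $P_\lambda$ ($\lambda\in P$ dominant) be the nonsymmetric and symmetric Heckman--Opdam Jacobi polynomials. We normalize them to have norm one in $L^2(X,\delta\,dx)$. In type $A$ they are the Jack polynomials.

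\begin{theorem}\label{thm:compact}
For all $\lambda\in P$ and $x\in X$,
\[
[E_\lambda](x)\asymp v(\lambda)M(x,\lambda).
\]
For dominant $\lambda$ we have $|P_\lambda(0)|\asymp v(\lambda)$ and $|P_\lambda(x)/P_\lambda(0)|\lesssim M(x,\lambda)$.
\end{theorem}

Consider a symmetric space of compact type with restricted roots $\Sigma$ and multiplicities $m_\alpha$. On a maximal flat its spherical functions are $\psi_\lambda=P_\lambda/P_\lambda(0)$, with $R=2\Sigma$ and $k_{2\alpha}=m_\alpha/2$ \cite[Part I, Ch.~5]{HeS}. We obtain Conjecture~1.2 of Zhang \cite{Zh}.

\begin{corollary}\label{cor:zhang}
On every symmetric space of compact type, for all $\lambda$ and $x$,
\[
|\psi_\lambda(x)|\le C\sum_{w\in W}\prod_{\alpha\in\Sigma_+}\bigl(1+|\langle w\lambda,\alpha\rangle\sin\alpha(x)|\bigr)^{-m_\alpha/2}.
\]
\end{corollary}

In the flat geometry, let $e_\lambda(x)$ be the Dunkl kernel evaluated at $(i\lambda,x)$. Here $W$ may be any finite reflection group.

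\begin{theorem}\label{thm:flat}
For all $x,\lambda\in\fa$ we have $[e_\lambda](x)\asymp M(x,\lambda)$.
\end{theorem}

In the noncompact geometry, let $F_\lambda$ be the Heckman--Opdam hypergeometric function. For $R=2\Sigma$ and $k_{2\alpha}=m_\alpha/2$, the function $F_{i\lambda}(x)$ is Harish-Chandra's spherical function $\varphi_\lambda(\exp x)$. Let $R^0_+$ be the set of $\alpha\in R_+$ with $\alpha/2\notin R$.

\begin{theorem}\label{thm:noncompact}
Let $k>0$. For all $\lambda\in\fa$ and $x\in\overline{\fa_+}$ we have
\[
|F_{i\lambda}(x)|\lesssim e^{-\rho(x)}M^*(x,\lambda),
\]
where
\[
M^*(x,\lambda)=\sum_{w\in W}
\frac{\prod_{\alpha\in R^0_+}\bigl(1+\min\{\alpha(x),|\alpha(w\lambda)|^{-1}\}\bigr)}
{\prod_{\alpha\in R_+}\bigl(1+|\alpha(w\lambda)|\min\{1,\alpha(x)\}\bigr)^{k_\alpha}}.
\]
\end{theorem}

Theorem \ref{thm:compact} implies the Bernstein inequality $\delta|P_\lambda|^2\lesssim1$. We also control its constant as the multiplicities grow. Put $\kappa=1+\max_\alpha k_\alpha$.

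\begin{theorem}\label{thm:k}
There is a constant $C$ depending only on $R$ such that, for all $k\ge0$, all $\lambda$ and all $x$,
\[
\delta(x)|E_\lambda(x)|^2\le C\kappa^{r(r+3)/2},\qquad
\delta(x)|P_\lambda(x)|^2\le C\kappa^{r(r+3)/2}.
\]
\end{theorem}

For $R=BC_1$, the quantity $\delta|P_\lambda|^2$ is the one studied in \cite{NEM,HS,BL}. The optimal exponent there is $1/2$, so the exponent in Theorem \ref{thm:k} is not optimal; the content is polynomial growth in every rank. Our lower bounds concern only the nonsymmetric functions. The symmetric ones have zeros, just as $\cos nx$ does while $e^{inx}$ does not.

\subsection{Previous results}

\emph{Compact case.} Suppose that $\lambda$ stays in a cone away from the walls. Then Corollary \ref{cor:zhang} was proved by Clerc \cite{Cl} for $x$ in a compact set of regular points, and by Marshall \cite{Ma} for $x$ near the origin. Zhang \cite{Zh} proved the full bound for the characters of $\mathrm{SU}(3)$ and stated the conjecture. Li and Zhang \cite{LZ} treat characters of general compact Lie groups by estimating Weyl alternants. Characters are the case $k\equiv1$, where there is an explicit formula.

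\emph{Flat case.} Langen \cite{La} obtained uniform bounds for regular spectral parameters. Chang, Li, Wen and Wu \cite[Prop.~1.2]{CLWW} proved $|e_\lambda(x)|\lesssim\delta(x)^{-1/2}v(\lambda)^{-1}$ for $|x|\asymp1$. That bound blows up at the walls, and it follows from the upper half of Theorem \ref{thm:flat}. For $k\equiv1$ and crystallographic $R$, Brumley, Marshall, Matz and Peterson \cite[Thm.~2.5]{BMMP} proved the bound $M$ for the symmetrized kernel.

\emph{Noncompact case.} Stationary phase bounds for bounded $x$ are in \cite{DKV,Ma,BP}. For $\lambda=0$ the bound of Theorem \ref{thm:noncompact} is known and has the exact order \cite{An,Sch}. For complex groups the theorem is \cite[Thm.~2.5]{BMMP}. For general real groups, \cite[Thm.~2.4]{BMMP} gives the numerators in $M^*$, with a loss $(1+|\lambda|)^a$ in place of the decay given by the denominators. That theorem also allows $\lambda$ a small imaginary part, which we do not consider.

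To our knowledge, the full upper bounds were known in irreducible higher rank only where explicit formulas are available, and the matching lower bounds are new.

\subsection{Method}

Near a point $x_0$, each geometry looks like the flat geometry of the roots that are singular at $x_0$. We cut off an eigenfunction near $x_0$ and expand it in the Dunkl transform of that subsystem. The transform is concentrated within bounded distance of $W\lambda$. Plancherel's theorem and Cauchy--Schwarz then bound the eigenfunction by its local $L^2$ norm times the Dunkl kernel of the subsystem. This gives an induction on the rank that loses only constants. Running the comparison in the opposite direction gives the lower bounds.

\section{Background}\label{sec:background}

Write $(wf)(x)=f(w^{-1}x)$, let $s_\alpha$ be the reflection in $\alpha$, and put $h=\sigma'/\sigma$. In each geometry define
\[
H_\xi=\partial_\xi+\sum_{\alpha>0}k_\alpha\alpha(\xi)\,h(\alpha(x))\,(1-s_\alpha),\qquad \xi\in\fa.
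\]
The poles of $h(\alpha(x))$ are simple and lie in the fixed set of $s_\alpha$ in $X$. Hence $H_\xi$ preserves smoothness. We have $wH_\xi w^{-1}=H_{w\xi}$ and
\begin{equation}\label{eq:leibniz}
H_\xi(\chi f)=\chi H_\xi f+(\partial_\xi\chi)f+\sum_{\alpha>0}k_\alpha\alpha(\xi)\,h(\alpha(x))(\chi-s_\alpha\chi)\,s_\alpha f.
\end{equation}
We use the following standard facts.

\subsection*{Flat case \cite{dJ}}
The $H_\xi$ are the Dunkl operators; the multiplicities of proportional roots simply add. We have $H_\xi e_\lambda=i\lambda(\xi)e_\lambda$, $e_\lambda(0)=1$, and
\[
e_\lambda(x)=e_x(\lambda)=e_{w\lambda}(wx),\qquad e_{t\lambda}(x)=e_\lambda(tx).
\]
For a suitable constant $c_k>0$ put $u_\mu=c_k\delta(\mu)^{1/2}e_\mu$. Let $d\mu$ be Lebesgue measure, and set $\tilde\mu=\mu$. For $f\in C_c^\infty(X)$, the transform $\hat f(\mu)=\int f\,\overline{u_\mu}\,\delta\,dx$ satisfies
\begin{equation}\label{eq:plancherel}
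f=\int\hat f(\mu)u_\mu\,d\mu,\qquad \int|\hat f(\mu)|^2d\mu=\int|f|^2\delta\,dx.
\end{equation}
It turns $H_\xi$ into multiplication by $i\mu(\xi)$. If $f$ is supported in $|x|<L$, then $g(z)=\int fe_z\delta\,dx$ is entire and
\begin{equation}\label{eq:PW}
|g(z)|\le C_{f,N}(1+|z|)^{-N}e^{L|\im z|}\quad\text{for every }N.
\end{equation}

We also use the flat theory for root systems that do not span $\fa$. The kernel is then the kernel on the span times an ordinary exponential on the orthogonal complement. The facts above remain true, and Theorem \ref{thm:flat} on the span implies the same statement on $\fa$.

\subsection*{Compact case \cite[\S2]{Op}}
Put $\Delta_\alpha=(1-e^{-i\alpha})^{-1}(1-s_\alpha)-\frac12$. The Cherednik operators are $D_\xi=-i\partial_\xi+\sum_{\alpha>0}k_\alpha\alpha(\xi)\Delta_\alpha$. Equivalently,
\begin{equation}\label{eq:cherednik}
iD_\xi=H_\xi-\frac i2\sum_{\alpha>0}k_\alpha\alpha(\xi)s_\alpha.
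\end{equation}
They are symmetric in $L^2(X,\delta\,dx)$. The $E_\mu$ form an orthonormal basis, and $E_\mu$ is a trigonometric polynomial with frequencies in $\mu+Q$. Moreover
\[
D_\xi E_\mu=\tilde\mu(\xi)E_\mu,\qquad
\tilde\mu=\mu+\frac12\sum_{\alpha>0}k_\alpha\,\epsilon(\alpha(\mu))\,\alpha,
\]
where $\epsilon(t)=1$ for $t>0$ and $\epsilon(t)=-1$ for $t\le0$. The map $\mu\mapsto\tilde\mu$ is injective, and $|\tilde\mu-\mu|\lesssim1$. The span of the $E_\mu$ with $\mu\in W\lambda$ is $W$-stable, and its invariant vectors are the multiples of $P_\lambda$.

Put $u_\mu=E_\mu$ and let $d\mu$ be counting measure on $P$. Then \eqref{eq:plancherel} holds, and the transform turns $iD_\xi$ into multiplication by $i\tilde\mu(\xi)$.

\subsection*{Noncompact case \cite{Op}, \cite[Part I, Ch.~4]{HeS}}
Here $k>0$. Opdam's function $G_z$ is smooth on $\fa$, entire in $z\in\fa_{\mathbb C}$, and characterized by $G_z(0)=1$ and
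\begin{equation}\label{eq:G}
H_\xi G_z=z(\xi)G_z+\frac12\sum_{\alpha>0}k_\alpha\alpha(\xi)s_\alpha G_z.
\end{equation}
We have $F_z=|W|^{-1}\sum_wwG_z$ and $|G_{iz}(x)|\le|W|^{1/2}e^{|x||\im z|}$ \cite[Thm.~3.15, Prop.~6.1]{Op}. If $f\in C_c^\infty$ is supported in $|x|<L$, then $g(z)=\int fG_{iz}\delta\,dx$ satisfies \eqref{eq:PW} \cite[Thm.~8.6]{Op}.

The $\bc$-function is a constant multiple of $\prod_{\alpha>0}\bc_\alpha$, where
\[
\bc_\alpha(z)=\frac{\Gamma(\langle z,\alpha^\vee\rangle+\frac12k_{\alpha/2})}{\Gamma(\langle z,\alpha^\vee\rangle+\frac12k_{\alpha/2}+k_\alpha)}
\]
and $k_{\alpha/2}=0$ if $\alpha/2\notin R$. For real $\lambda$, Stirling's formula gives
\begin{equation}\label{eq:c}
|\bc_\alpha(i\lambda)|\asymp(1+|\alpha(\lambda)|)^{-k_\alpha}\cdot
\begin{cases}1+|\alpha(\lambda)|^{-1},&\alpha\in R_+^0,\\ 1,&\text{otherwise.}\end{cases}
\end{equation}
Opdam's Plancherel theorem \cite[Thm.~9.13]{Op} states that
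\begin{equation}\label{eq:opdam}
\int_\fa\sum_{w\in W}\Bigl|\int f\,(wG_{i\lambda})\,\delta\,dx\Bigr|^2\frac{d\lambda}{|\bc(i\lambda)|^2}=\mathrm{const}\int|f|^2\delta\,dx.
\end{equation}
One may equally integrate over a single chamber, because the integrand is $W$-invariant. Indeed, for a simple root $\alpha$ put $t=i\langle\lambda,\alpha^\vee\rangle$ and $k'=k_\alpha+2k_{2\alpha}$. Then $G_{is_\alpha\lambda}=(t+k')^{-1}(ts_\alpha+k')G_{i\lambda}$, and this element of $\mathbb C[W]$ is unitary.

Finally, for regular $\lambda\in\fa$ and $x\in\fa_+$ there is the absolutely convergent expansion
\begin{equation}\label{eq:HC}
e^{\rho(x)}F_{i\lambda}(x)=\sum_{w\in W}\bc(iw\lambda)\sum_{\nu\in Q_+}\Gamma_\nu(iw\lambda)\,e^{\langle iw\lambda-\nu,x\rangle}.
\end{equation}
Here $Q_+$ is the monoid generated by $R_+$. The coefficients are determined by $\Gamma_0=1$, by $\Gamma_\nu=0$ off $Q_+$, and by
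\begin{equation}\label{eq:recursion}
\langle\nu,\nu-2z\rangle\Gamma_\nu(z)=2\sum_{\alpha>0}k_\alpha\sum_{j\ge1}\langle\nu-j\alpha+\rho-z,\alpha\rangle\Gamma_{\nu-j\alpha}(z).
\end{equation}

\subsection*{A normalized majorant}
In each geometry put
\[
\Theta(x,\lambda)=\sum_{w\in W}\prod_{\alpha>0}\Bigl(|\sigma(\alpha(x))|+\frac1{1+|\alpha(w\lambda)|}\Bigr)^{-k_\alpha}.
\]
This function is $W$-invariant in each variable. Since $(s+\frac1{1+t})(1+t)=1+s+st$,
\begin{equation}\label{eq:ThetaM}
\Theta(x,\lambda)\asymp v(\lambda)M(x,\lambda)\quad\text{for $x$ in a fixed bounded set.}
\end{equation}
With $\gamma=\sum_{\alpha>0}k_\alpha$, we have for all $x,\lambda,\mu$
\begin{equation}\label{eq:temperate}
\Theta(x,\mu)\lesssim(1+|\mu-\lambda|)^\gamma\Theta(x,\lambda),\qquad
v(\mu)\lesssim(1+|\mu-\lambda|)^\gamma v(\lambda).
\end{equation}
All $L^2$ norms on subsets of $X$ are taken with respect to $\delta\,dx$.

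\section{Three lemmas}

In this section a flat root system need not span $\fa$.

Call a smooth function \emph{tame} if it and each of its derivatives are bounded by constants times $\kappa$, where the constants are independent of $k$ and of all spectral parameters.

Let $U\subset X$ be open and $W$-invariant. A \emph{packet} on $U$ with frequencies $\lambda_1,\dots,\lambda_n\in\fa$ is a family $f_1,\dots,f_n\in C^\infty(U)$ such that every $wf_j$ belongs to the family, and
\[
H_\xi f_j=i\lambda_j(\xi)f_j+\sum_lb^\xi_{jl}f_l\qquad(|\xi|=1)
\]
with tame coefficients $b^\xi_{jl}$.

For example, let $f$ be $e_\lambda$, $E_\lambda$ or $G_{i\lambda}$, according to the geometry. By \eqref{eq:cherednik}, \eqref{eq:G} and the equivariance of $H_\xi$, the family $(wf)_{w\in W}$ is a packet on $X$ with constant coefficients. Its frequencies are the $w\tilde\lambda$, where $\tilde\lambda=\lambda$ outside the compact case.

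The first lemma says that a packet is localized in frequency. A related iteration of the product rule over a Weyl orbit is used for multiplier kernels in \cite{CLWW}.

\begin{lemma}\label{lem:local}
In the flat or compact geometry, let $(f_j)$ be a packet on $U$, and put $d(\mu)=\min_j|\tilde\mu-\lambda_j|$. For $\chi\in C_c^\infty(U)$ and every integer $N\ge0$,
\[
\int\bigl(1+d(\mu)/\kappa\bigr)^{2N}|\widehat{\chi f_j}(\mu)|^2d\mu\le C\sum_l\|f_l\|^2_{L^2(U)}.
\]
The constant depends only on $R$, $n$, $N$, the tameness constants, and bounds for finitely many derivatives of $\chi$.
\end{lemma}

\begin{proof}
For $N=0$ this is \eqref{eq:plancherel}. Let $\mathcal D_\xi$ be $H_\xi$ in the flat case and $iD_\xi$ in the compact case. By \eqref{eq:leibniz}, \eqref{eq:cherednik} and the definition of a packet,
\[
(\mathcal D_\xi-i\lambda_j(\xi))(\chi f_j)=\kappa\sum_l\chi^\xi_{jl}f_l .
\]
Each $\chi^\xi_{jl}$ is a linear combination, with bounded coefficients, of the functions
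\[
\kappa^{-1}b_{jl}^\xi\chi,\qquad\partial_\xi\chi,\qquad h(\alpha(x))(\chi-s_\alpha\chi),\qquad s_\alpha\chi .
\]
So it lies in $C_c^\infty(U)$, and its $C^m$ norm is controlled by the $C^{m+1}$ norm of $\chi$. Take transforms and let $\xi$ run over an orthonormal basis. This gives
\[
\frac{d(\mu)}\kappa|\widehat{\chi f_j}(\mu)|\le\frac{|\tilde\mu-\lambda_j|}{\kappa}|\widehat{\chi f_j}(\mu)|\le\sum_{\xi,l}|\widehat{\chi_{jl}^\xi f_l}(\mu)|.
\]
The assertion for $N$ now follows from the assertion for $N-1$, applied to $\chi$ and to the $\chi^\xi_{jl}$.
\end{proof}

The next lemma is a standard argument of Logvinenko--Sereda type.

\begin{lemma}\label{lem:sampling}
Let $A,L\ge1$, and let $\Xi:\fa\to(0,\infty)$ satisfy $\Xi(\mu)\le A(1+L|\mu-\lambda|)^A\,\Xi(\lambda)$ for all $\lambda,\mu$. Let $g$ be entire, with $|g(z)|e^{-L|\im z|}$ bounded. Suppose that $m=\sup_\fa|g|/\Xi$ is finite. Then there is a ball in $\fa$ of radius $c/L$ on which
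\[
|g(\lambda)|\ge c\,m\,\Xi(\lambda)\quad\text{and}\quad|\alpha(\lambda)|\ge c/L\ \text{ for all }\alpha\in R.
\]
Here $c>0$ depends only on $A$, $\fa$ and $R$.
\end{lemma}

\begin{proof}
Rescale so that $L=1$. By the Paley--Wiener theorem, $g=g*\phi$ on $\fa$ for a fixed Schwartz function $\phi$. Hence $|\nabla g|\le C_Am\,\Xi$.

Choose $\lambda_0$ with $|g(\lambda_0)|\ge m\,\Xi(\lambda_0)/2$. On a ball of fixed radius $c_1$ about $\lambda_0$ we have $|g|\ge m\,\Xi(\lambda_0)/4$, and $\Xi$ is comparable to $\Xi(\lambda_0)$. Fix a unit vector $\eta\in\fa_+$, and choose $w$ with $\lambda_0\in w\overline{\fa_+}$. A small ball about $\lambda_0+\frac12c_1w\eta$ has the required properties.
\end{proof}

\begin{lemma}\label{lem:L2}
Let $f_\lambda=e_\lambda$ in the flat case and $f_\lambda=G_{i\lambda}$ in the noncompact case. There is a constant $C$ such that, for all $L\ge1$ and $\lambda\in\fa$,
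\[
\|f_\lambda\|_{L^2(|x|<L)}\lesssim L^C/v(\lambda).
\]
\end{lemma}

\begin{proof}
Let $\phi\in C_c^\infty$ be supported in $|x|<L$ and have $L^2$ norm one. Put $g(z)=\int\phi f_z\delta\,dx$. By \eqref{eq:PW}, $m=\sup_\fa|g|v$ is finite.

By \eqref{eq:plancherel} or \eqref{eq:opdam}, $\int|g|^2p\,d\lambda\lesssim1$, where $p(\lambda)$ is $\delta(\lambda)$ or $|\bc(i\lambda)|^{-2}$ respectively. Apply Lemma \ref{lem:sampling} with $\Xi=1/v$. On the resulting ball we have $p\gtrsim L^{-C}v^2$, using \eqref{eq:c} in the noncompact case. Hence $m^2L^{-C-r}\lesssim1$. Now take the supremum over $\phi$.
\end{proof}

The flat case of Lemma \ref{lem:L2} also follows from the heat kernel bounds of \cite{ADH}.

\section{Comparison with a flat model}

Fix $x_0\in\fa$ and put
\[
S=\{\alpha\in R:\sigma(\alpha(x_0))=0\}.
\]
This is a root subsystem, and its reflection group $W_S$ fixes $x_0$ in $X$. We write $H^S_\xi$, $e^S_\mu$, $u_\mu^S$, $\delta_S$, $v_S$, $\Theta_S$ for the objects of the \emph{flat} geometry of $(S,k|_S)$ on $\fa$.

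A \emph{chart} at $x_0$ is an open ball $B$ centered at $0$ such that $\sigma(\alpha(x_0+y))\ne0$ for all $\alpha\notin S$ and $y\in\overline{2B}$. In the compact case we also require $|\alpha(y)|<\pi$ on $2B$ for all $\alpha\in R$, so that $x_0+2B$ embeds in $X$. Put $U=W(x_0+2B)$. In this section constants may depend on the chart.

For $f\in C^\infty(U)$ write $f^0(y)=f(x_0+y)$. On $2B$ we have
\begin{equation}\label{eq:chart}
(H_\xi f)^0=H^S_\xi f^0+\sum_{\alpha>0}b^\xi_\alpha\,(f-s_\alpha f)^0,
\end{equation}
where the coefficients
\[
b_\alpha^\xi(y)=k_\alpha\alpha(\xi)\cdot\begin{cases}h(\alpha(y))-1/\alpha(y),&\alpha\in S,\\ h(\alpha(x_0+y)),&\alpha\notin S\end{cases}
\]
are tame. The function $q(y)=(\delta(x_0+y)/\delta_S(y))^{1/2}$ is smooth, positive and $W_S$-invariant on $2B$. Its logarithmic derivative $\partial_\xi\log q=\sum_{\alpha>0}b_\alpha^\xi$ is tame.

On $2B$ we have $|\sigma(\alpha(x_0+y))|\asymp|\alpha(y)|$ for $\alpha\in S$, and $|\sigma(\alpha(x_0+y))|\gtrsim1$ for $\alpha\notin S$. Comparing the factors root by root gives
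\begin{equation}\label{eq:match}
\sum_{w\in W}\Theta_S(y,w\lambda)\asymp q(y)\,\Theta(x_0+y,\lambda).
\end{equation}

\begin{proposition}\label{prop:upper}
Assume the upper bound of Theorem \ref{thm:flat} for $S$. Let $f$ be $e_\lambda$, $E_\lambda$ or $G_{i\lambda}$, according to the geometry. Then
\[
[f](x)\lesssim\|f\|_{L^2(U)}\,\Theta(x,\lambda)\qquad(x\in x_0+B).
\]
\end{proposition}

\begin{proof}
Put $f_w=q\,(wf)^0$ for $w\in W$. For $s\in W_S$ we have $sf_w=f_{sw}$. By \eqref{eq:chart} and the properties of $q$, the family $(f_w)$ is a packet on $2B$ for the flat geometry of $S$, with frequencies $w\tilde\lambda$. Also
\[
\int_{2B}|f_w|^2\delta_S\,dy\le\|f\|_{L^2(U)}^2 .
\]
Fix $\chi\in C_c^\infty(2B)$ with $\chi=1$ on $B$. Apply the inversion formula for $S$ to $\chi f_w$, then Cauchy--Schwarz and Lemma \ref{lem:local}. For $y\in B$ we get
\begin{equation}\label{eq:main}
q(y)^2[f](x_0+y)^2\le C\|f\|^2_{L^2(U)}\int_\fa\bigl(1+d(\mu)/\kappa\bigr)^{-2N}|u^S_\mu(y)|^2d\mu .
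\end{equation}
Here $d(\mu)=\dist(\mu,W\tilde\lambda)$, and $C$ is independent of $k$ and $\lambda$.

By the hypothesis, \eqref{eq:ThetaM} and \eqref{eq:temperate},
\[
|u_\mu^S(y)|\lesssim v_S(\mu)|e^S_\mu(y)|\lesssim\Theta_S(y,\mu)\lesssim(1+d(\mu))^\gamma\sum_{w\in W}\Theta_S(y,w\lambda).
\]
Insert this in \eqref{eq:main} with $N\ge\gamma+r+1$, and use \eqref{eq:match}.
\end{proof}

For the converse we transplant a Dunkl kernel of $S$ to $X$.

\begin{proposition}\label{prop:lower}
In the flat or compact geometry, let $B$ be so small that any two of the sets $w(x_0+2B)$ are equal or disjoint. Assume the lower bound of Theorem \ref{thm:flat} for $S$. Assume also that $|u_\mu(x)|\lesssim\Theta(x,\mu)$ for all $\mu$ and all $x\in x_0+B$.

Then there is $A>0$ such that, for every $\lambda$ and every $x\in x_0+B$, some $\mu$ satisfies
\[
\dist(\mu,W\lambda)\le A,\qquad|u_\mu(x)|\gtrsim\Theta(x,\lambda).
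\]
In the compact case, where $\lambda\in P$, one can take $\mu\in\lambda+Q$.
\end{proposition}

\begin{proof}
Write $x=x_0+y$. The lower bound for $S$, the $W_S$-invariance of $v_S$, \eqref{eq:ThetaM} and \eqref{eq:match} give
\[
\sum_{w\in W}v_S(w\lambda)|e^S_{w\lambda}(y)|\gtrsim\Theta(x,\lambda).
\]
Choose $\nu\in W\lambda$ giving the largest term. Define $f$ on $U$ by $f^0=v_S(\nu)e_\nu^S$ on $2B$, and by $f=0$ on the other components of $U$. Then $|f(x)|\gtrsim\Theta(x,\lambda)$. Lemma \ref{lem:L2} for $S$ gives $\|f\|_{L^2(U)}\lesssim1$.

We claim that $(wf)_{w\in W}$ is a packet on $U$ with frequencies $w\nu$. By equivariance it suffices to check the equation for $f$. On $x_0+2B$ it is \eqref{eq:chart}. On any other component,
\[
H_\xi f=-\sum_{\alpha>0}k_\alpha\alpha(\xi)\,h(\alpha(\cdot))\,s_\alpha f .
\]
There $s_\alpha f$ vanishes unless the component is $s_\alpha(x_0+2B)$. In that case $\alpha\notin S$, so the coefficient is tame on the component. This proves the claim.

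Fix $\chi\in C_c^\infty(x_0+2B)$ with $\chi=1$ on $x_0+B$. By \eqref{eq:plancherel},
\[
f(x)=\int\widehat{\chi f}(\mu)u_\mu(x)\,d\mu .
\]
The convergence is uniform on $x_0+B$, by Lemma \ref{lem:local} and the assumed upper bound.

In the compact case we can restrict to one coset of $Q$. Let $Z\subset X$ be the finite group on which all $e^{i\alpha}$ equal $1$. Then $E_\mu(x+z)=e^{i\mu(z)}E_\mu(x)$ for $z\in Z$. By the definition of a chart, $x+z\notin x_0+2B$ for $z\ne0$. Therefore
\[
f(x)=\sum_{z\in Z}e^{-i\lambda(z)}(\chi f)(x+z)=|Z|\sum_{\mu\in\lambda+Q}\widehat{\chi f}(\mu)u_\mu(x).
\]
In this case let $d\mu$ now be counting measure on $\lambda+Q$.

Put $d(\mu)=\dist(\mu,W\lambda)$ and take $N\ge\gamma+r+1$. Since $|\tilde\mu-\mu|\lesssim1$, Cauchy--Schwarz and Lemma \ref{lem:local} give
\[
\Theta(x,\lambda)^2\lesssim\int(1+d(\mu))^{-2N}|u_\mu(x)|^2d\mu .
\]
By hypothesis and \eqref{eq:temperate}, $|u_\mu(x)|\lesssim(1+d(\mu))^\gamma\Theta(x,\lambda)$. So the region $d>A$ contributes $\lesssim A^{-1}\Theta(x,\lambda)^2$. For a large fixed $A$, this can be absorbed in the left side. The region $d\le A$ has bounded measure, so it contains a suitable $\mu$.
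\end{proof}

\section{Proof of Theorem \ref{thm:flat}}

We use induction on the rank; rank zero is trivial. The case $x=0$ is also trivial. Both sides are invariant under $(x,\lambda)\mapsto(tx,\lambda/t)$, so we may assume $|x|=1$.

Cover the unit sphere by finitely many sets $x_0+B$ with $|x_0|=1$. Take each chart of radius at most $1/2$, and small enough for Proposition \ref{prop:lower}. Each associated $S$ is orthogonal to $x_0$, so it has rank less than $r$.

Proposition \ref{prop:upper}, Lemma \ref{lem:L2} with $L=2$, and \eqref{eq:ThetaM} give
\[
[e_\lambda](x)\lesssim\Theta(x,\lambda)/v(\lambda)\asymp M(x,\lambda).
\]
By scaling, this proves the upper bound for all $x$.

Proposition \ref{prop:lower} now applies. Note that $|u_\mu|\lesssim v(\mu)|e_\mu|$, and that $[e_\mu]$ is $W$-invariant in $\mu$. Hence there is a constant $A$ with the following property: for $|x|=1$ and every $\lambda'$, some $\mu$ satisfies
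\begin{equation}\label{eq:near}
|\mu-\lambda'|\le A,\qquad[e_\mu](x)\gtrsim M(x,\lambda').
\end{equation}

To pass to a prescribed parameter we use de Jeu's energy computation \cite{dJ}. The functions $\phi_w(\lambda)=e_{wx}(\lambda)$ satisfy
\[
\partial_\xi\phi_w=i\langle wx,\xi\rangle\phi_w-\sum_{\alpha>0}k_\alpha\frac{\alpha(\xi)}{\alpha(\lambda)}(\phi_w-\phi_{s_\alpha w}).
\]
For $\lambda,\xi\in\fa_+$ it follows that
\[
\partial_\xi\sum_w|\phi_w|^2=-\sum_{\alpha>0}k_\alpha\frac{\alpha(\xi)}{\alpha(\lambda)}\sum_w|\phi_w-\phi_{s_\alpha w}|^2\le0 .
\]
Since $\sum_w|\phi_w(\lambda)|^2=[e_\lambda](x)^2$, we get $[e_\lambda]\ge[e_{\lambda+\xi}]$ for all $\lambda,\xi\in\overline{\fa_+}$.

Fix $\eta$ such that the closed ball of radius $A$ about $\eta$ lies in $\fa_+$. Given $\lambda\in\overline{\fa_+}$, apply \eqref{eq:near} with $\lambda'=\lambda+\eta$. Then $\mu-\lambda\in\fa_+$, and so
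\[
[e_\lambda](x)\ge[e_\mu](x)\gtrsim M(x,\lambda+\eta)\asymp M(x,\lambda).
\]
Both ends are $W$-invariant in $\lambda$. This completes the induction. \qed

\section{Proof of Theorem \ref{thm:compact}}

Cover the torus by finitely many sets $x_0+B$, with charts small enough for Proposition \ref{prop:lower}. Theorem \ref{thm:flat} holds for each associated $S$. Since $E_\lambda$ has norm one, Proposition \ref{prop:upper} gives
\[
[E_\lambda](x)\lesssim\Theta(x,\lambda)\asymp v(\lambda)M(x,\lambda).
\]
Proposition \ref{prop:lower} then provides $\mu\in\lambda+Q$ with $\dist(\mu,W\lambda)\le A$ and $|E_\mu(x)|\gtrsim\Theta(x,\lambda)$. The lower bound for $[E_\lambda]$ therefore follows from the next lemma.

\begin{lemma}
For each $A$ there is a constant $C$ such that $[E_\mu]\le C[E_\lambda]$ on $X$ whenever $\mu\in\lambda+Q$ and $\dist(\mu,W\lambda)\le A$.
\end{lemma}

\begin{proof}
We use the intertwiners of Cherednik, Knop and Sahi (see \cite{Sa}). We include the computation in order to cover nonreduced systems. Everything factors over the components of $R$, so assume that $R$ is irreducible.

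\emph{Notation.} Let $\alpha_1,\dots,\alpha_r$ be the simple roots. Let $\theta$ be the dominant root of minimal length, and put $\alpha_0=-\theta$. Set
\begin{align*}
a_0(\mu)&=1-\langle\mu,\theta^\vee\rangle,& k_0&=k_\theta,\\
a_j(\mu)&=\langle\mu,\alpha_j^\vee\rangle,& k_j&=k_{\alpha_j}+2k_{2\alpha_j}\qquad(j\ge1).
\end{align*}
The affine reflections $s_j\mu=\mu-a_j(\mu)\alpha_j$ generate $Q\rtimes W$. Let them act on functions by $s_je^{i\mu}=e^{is_j\mu}$, so that $s_0f=e^{i\theta}s_\theta f$. Each $s_j$ preserves the $L^2$ norm and every seminorm $f\mapsto[f](x)$.

\emph{Commutation relations.} We have $w\Delta_\alpha w^{-1}=\Delta_{w\alpha}$ and $\Delta_\alpha+\Delta_{-\alpha}=-s_\alpha$. Hence
\[
s_jD_\xi s_j=D_{s_j\xi}-k_j\alpha_j(\xi)s_j\qquad(j\ge1).
\]
For a positive root $\alpha\ne\theta$, the number $\langle\theta,\alpha^\vee\rangle$ is $0$ or $1$. If it is $0$, then $s_0\Delta_\alpha s_0=\Delta_\alpha$. If it is $1$, then $\alpha'=-s_\theta\alpha$ is a positive root of the same kind, and
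\[
s_0\Delta_\alpha s_0=(1-e^{i\alpha'})^{-1}(1-e^{i\alpha'}s_{\alpha'})-\tfrac12=-\Delta_{\alpha'} .
\]
Similarly,
\[
s_0\Delta_\theta s_0=(1-e^{i\theta})^{-1}(1-e^{2i\theta}s_\theta)-\tfrac12=-\Delta_\theta+s_0 .
\]
Summing gives $s_0D_\xi s_0=D_{s_\theta\xi}+\theta(\xi)-k_0\alpha_0(\xi)s_0$. So for all $j\ge0$,
\begin{equation}\label{eq:intertwine}
D_\xi s_jE_\lambda=\langle s_j\tilde\lambda,\xi\rangle s_jE_\lambda-k_j\alpha_j(\xi)E_\lambda .
\end{equation}

\emph{Eigenvalues.} Suppose that $a_j(\lambda)\ne0$. We claim that
\begin{equation}\label{eq:gap}
\widetilde{s_j\lambda}=s_j\tilde\lambda,\qquad|a_j(\tilde\lambda)|\ge1+k_j .
\end{equation}
Take $p$ in the open alcove $\{a_0,\dots,a_r>0\}$, and consider the positive system
\[
R_\lambda=\{\alpha\in R:\langle\lambda-p,\alpha^\vee\rangle>0\}.
\]
Then $\tilde\lambda=\lambda+\rho_\lambda$, where $\rho_\lambda=\frac12\sum_{\alpha\in R_\lambda}k_\alpha\alpha$.

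Among the hyperplanes $\langle\cdot,\alpha^\vee\rangle=n$ with $n\in\Z$, only $a_j=0$ separates $p$ from $s_jp$. It does not contain $\lambda$, so replacing $p$ by $s_jp$ does not change $R_\lambda$. Thus $R_{s_j\lambda}=s_{\alpha_j}R_\lambda$, which gives the first claim.

Let $\beta=\pm\alpha_j$, with the sign of the nonzero integer $a_j(\lambda)$. Since $0<a_j(p)<1$, we have $\beta\in R_\lambda$. In $\langle\rho_\lambda,\beta^\vee\rangle$, the contributions of the roots $\alpha\in R_\lambda$ with $s_\beta\alpha\in R_\lambda$ cancel. The remaining roots contribute nonnegatively, and the multiples of $\beta$ contribute at least $k_j$. This gives the second claim.

\emph{Conclusion.} Put $t=k_j/a_j(\tilde\lambda)$, so that $|t|\le k_j/(1+k_j)$. By \eqref{eq:intertwine} and \eqref{eq:gap}, $(s_j+t)E_\lambda$ is a multiple of $E_{s_j\lambda}$. Its $L^2$ norm is at least $1-|t|$, and $[(s_j+t)E_\lambda]\le(1+|t|)[E_\lambda]$. Therefore
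\[
[E_{s_j\lambda}]\le(1+2k_j)[E_\lambda].
\]
This also holds trivially when $a_j(\lambda)=0$.

Under the hypothesis of the lemma, $\mu=w\lambda+\nu$ with $\nu\in Q$ and $|\nu|\le A$. So $\mu$ is obtained from $\lambda$ by a word of bounded length in the $s_j$, and the lemma follows.
\end{proof}

It remains to treat $P_\lambda$. It is a unit vector in the span of the orthonormal functions $E_\mu$, $\mu\in W\lambda$. Hence
\begin{equation}\label{eq:PE}
|P_\lambda(x)|^2\le\sum_{\mu\in W\lambda}|E_\mu(x)|^2,
\end{equation}
and so $|P_\lambda(x)|\lesssim v(\lambda)M(x,\lambda)$. The $W$-average of $E_\lambda$ equals $tP_\lambda$ for some $t$ with $|t|\le1$. Evaluating at $0$ gives
\[
|P_\lambda(0)|\ge|E_\lambda(0)|=|W|^{-1/2}[E_\lambda](0)\gtrsim v(\lambda).
\]
This proves Theorem \ref{thm:compact} and Corollary \ref{cor:zhang}. \qed

\section{Proof of Theorem \ref{thm:noncompact}}

We first obtain the full decay in $\lambda$, with a polynomial loss in $x$. We then remove the loss using constant terms. That second step follows the strategy of \cite{BMMP}, with Lemma \ref{lem:sampling} in place of the maximum principle. For $x\in\overline{\fa_+}$ put
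\[
M_0(x,\lambda)=\sum_{w\in W}\prod_{\alpha>0}\bigl(1+|\alpha(w\lambda)|\min\{1,\alpha(x)\}\bigr)^{-k_\alpha}\le M^*(x,\lambda).
\]

\subsection*{Step 1. A bound with polynomial loss}
We show that
\begin{equation}\label{eq:crude}
[G_{i\lambda}](x)\lesssim(1+|x|)^Ce^{-\rho(x)}M_0(x,\lambda)\qquad(x\in\overline{\fa_+},\ \lambda\in\fa).
\end{equation}

We need charts with uniform constants. Let $\tau>1$ be large, depending only on $R$. One of the $r+1$ intervals $[\tau^j,\tau^{j+1})$, $0\le j\le r$, contains none of the $r$ values $\alpha_i(x)$ of the simple roots. Define $x_0$ by $\alpha_i(x_0)=0$ if $\alpha_i(x)<\tau^j$, and $\alpha_i(x_0)=\alpha_i(x)$ otherwise.

Then $x\in x_0+B$, where $B$ has radius $C_0\tau^j$ and $C_0$ depends only on $R$. Every positive root outside $S$ is at least $\tau^{j+1}$ at $x_0$. For large $\tau$ it is therefore at least $1$ on $x_0+2B$. Only finitely many pairs $(S,B)$ occur, and $h$ and all its derivatives are bounded on $[1,\infty)$. So the tameness constants and the constants in \eqref{eq:match} are independent of $x$. The same is then true of the constant in Proposition \ref{prop:upper}.

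That proposition and Lemma \ref{lem:L2} give
\[
[G_{i\lambda}](x)\lesssim(1+|x|)^C\,\Theta(x,\lambda)/v(\lambda).
\]
For $a,t\ge0$ we have $1+2\sinh(a/2)(1+t)\asymp e^{a/2}(1+t\min\{1,a\})$. Hence $\Theta/v\asymp e^{-\rho}M_0$, which proves \eqref{eq:crude}.

In particular the theorem holds for $|x|\le1$. For the rest we use induction on the rank, rank zero being trivial. By continuity we may assume $x\in\fa_+$. Put $L=|x|\ge1$.

\subsection*{Step 2. The constant term}
Choose a simple root $\beta$ with $\beta(x)$ maximal. From now on, let $S$ be the set of roots in the span of the other simple roots, and put $R'=R_+\setminus S$. Let $\eta\perp S$ satisfy $\beta(\eta)=1$. There is $c_0>0$, depending only on $R$, such that
\[
\alpha(x+t\eta)\ge c_0L+t\qquad(\alpha\in R',\ t\ge0).
\]
Let $F^S$, $\bc_S$ and $\rho_S$ be the noncompact objects of $S$. We extend $F^S_z$ to $\fa$ by the ordinary exponential in the direction $\eta$. The quotient $\bc'=\bc/\bc_S$ is a constant multiple of $\prod_{\alpha\in R'}\bc_\alpha$. It is $W_S$-invariant, because $W_S$ permutes $R'$.

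We claim that, for regular $\lambda\in\fa$,
\begin{equation}\label{eq:constant}
\Bigl|e^{\rho(x)}F_{i\lambda}(x)-\sum_{w\in W_S\backslash W}\bc'(iw\lambda)\,e^{\rho_S(x)}F^S_{iw\lambda}(x)\Bigr|\lesssim M_0(x,\lambda).
\end{equation}

Put $Y_w(t)=(e^\rho\cdot wG_{i\lambda})(x+t\eta)$. Equation \eqref{eq:G} and equivariance give
\[
H_\eta(wG_{i\lambda})=i\langle w\lambda,\eta\rangle wG_{i\lambda}+\frac12\sum_{\alpha\in R'}\pm k_\alpha\alpha(\eta)\,s_\alpha wG_{i\lambda},
\]
where the sign is that of the root $w^{-1}\alpha$. Since $h(a)=\frac12+O(e^{-a})$ for $a\ge c_0$, the vector $Y=(Y_w)$ satisfies $Y'=(J+\mathcal E(t))Y$. Here
\[
(JY)_w=i\langle w\lambda,\eta\rangle Y_w+\sum_{\alpha\in R',\ w^{-1}\alpha>0}k_\alpha\alpha(\eta)Y_{s_\alpha w},\qquad\|\mathcal E(t)\|\lesssim e^{-c_0L-t}.
\]

For $\alpha>0$, the condition $w^{-1}\alpha>0$ implies that $s_\alpha w$ is longer than $w$. So $J$ is the sum of an imaginary diagonal matrix and a strictly triangular matrix independent of $\lambda$. The Duhamel series for $e^{tJ}$ about the diagonal part therefore terminates. It gives $\|e^{tJ}\|\lesssim(1+|t|)^{|W|}$ for all real $t$, uniformly in $\lambda$.

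Since $M_0(x+t\eta,\lambda)\le M_0(x,\lambda)$, \eqref{eq:crude} gives $|Y(t)|\lesssim(L+t)^CM_0(x,\lambda)$. Thus
\[
Y^\infty(t)=Y(t)+\int_t^\infty e^{(t-s)J}\mathcal E(s)Y(s)\,ds
\]
is well defined and solves $(Y^\infty)'=JY^\infty$. The factor $e^{-c_0L}$ absorbs the power of $L$, so
\begin{equation}\label{eq:Y}
|Y^\infty(t)-Y(t)|\lesssim e^{-t/2}M_0(x,\lambda).
\end{equation}

To identify the average of $Y^\infty$, evaluate \eqref{eq:HC} at $x+t\eta$, with $x$ and $\lambda$ fixed. The sum of the terms with $\nu(\eta)>0$ tends to zero as $t\to\infty$. If $\nu(\eta)=0$, then only roots of $S$ contribute to \eqref{eq:recursion}, and for these $\langle\rho,\alpha\rangle=\langle\rho_S,\alpha\rangle$. So those $\Gamma_\nu$ are the coefficients for $S$. By \eqref{eq:HC} for $S$ and \eqref{eq:Y},
\[
\frac1{|W|}\sum_{w\in W}Y^\infty_w(t)-\sum_{w\in W_S\backslash W}e^{it\langle w\lambda,\eta\rangle}\bc'(iw\lambda)\,e^{\rho_S(x)}F^S_{iw\lambda}(x)\longrightarrow0 .
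\]
The left side is an exponential polynomial in $t$ with purely imaginary exponents. Hence it vanishes identically. Setting $t=0$ and using \eqref{eq:Y} proves \eqref{eq:constant}.

\subsection*{Step 3. Conclusion}
Suppose first that $|\alpha(\lambda)|\ge\varepsilon/L$ for all roots $\alpha$. For $\alpha\in R'$ we have $\alpha(x)\ge c_0L$, and so
\[
1+|\alpha(w\lambda)|^{-1}\le C_\varepsilon\bigl(1+\min\{\alpha(x),|\alpha(w\lambda)|^{-1}\}\bigr).
\]
By \eqref{eq:c}, $|\bc'(iw\lambda)|$ is at most $C_\varepsilon$ times the product of the factors with $\alpha\in R'$ in the $w$-th term of $M^*$. The induction hypothesis for $F^S$ supplies the factors with $\alpha\in S$. Since $\bc'$ is $W_S$-invariant, \eqref{eq:constant} yields
\begin{equation}\label{eq:generic}
e^{\rho(x)}|F_{i\lambda}(x)|\le C_\varepsilon M^*(x,\lambda)\quad\text{if }\min_\alpha|\alpha(\lambda)|\ge\varepsilon/L .
\end{equation}

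Now apply Lemma \ref{lem:sampling} to $g(z)=e^{\rho(x)}F_{iz}(x)$ and $\Xi=M^*(x,\cdot)$. We have $\min\{a,1/t\}\asymp a/(1+at)$ and $\alpha(x)\lesssim L$. So $\Xi$ satisfies the hypothesis of the lemma, with $A$ independent of $x$. The supremum $m=\sup|g|/\Xi$ is finite by \eqref{eq:crude}.

The lemma gives a point $\lambda$ with $|g(\lambda)|\ge cm\,\Xi(\lambda)$ at which \eqref{eq:generic} applies with $\varepsilon=c$. Hence $m\le C_c/c$, independently of $x$. \qed

\section{Proof of Theorem \ref{thm:k}}

In this section all constants are independent of $k$. For a flat system $S$ put
\[
\mathcal B_S=\sup_{y,\mu}\delta_S(y)|u_\mu^S(y)|^2 .
\]
Passing from the span of $S$ to $\fa$ changes this only by a power of $2\pi$. The charts and the constant in \eqref{eq:main} do not depend on $k$. Multiplying \eqref{eq:main} by $\delta_S(y)$ and taking $N=r+1$ gives
\begin{equation}\label{eq:kdescent}
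\delta(x)|f(x)|^2\le C\kappa^r\mathcal B_S\|f\|^2_{L^2(U)}\qquad(x\in x_0+B).
\end{equation}

In the flat geometry we need the following substitute for Lemma \ref{lem:L2}:
\begin{equation}\label{eq:PP}
\|u_\lambda\|^2_{L^2(|x|<2)}\le e^{4r}.
\end{equation}
It follows from the classical argument of Plancherel and P\'olya. Let $p\ge0$ be continuous and log-subharmonic on $\mathbb C$, with $p(z)e^{-2|\im z|}$ bounded. In the upper and lower half-planes, $p^2e^{-4|\im z|}$ is bounded and subharmonic. It is therefore dominated by the Poisson integral of its boundary values, so
\[
\int_{\mathbb R}p(t+is)^2dt\le e^{4|s|}\int_{\mathbb R}p(t)^2dt .
\]
The sub-mean value inequality on a unit disc now gives $\sup_{\mathbb R}p^2\le e^4\int_{\mathbb R}p^2$.

Let $\phi\in C_c^\infty$ be supported in $|x|<2$. Then $|\hat\phi|$ is the restriction to $\fa$ of
\[
p(z)=|g(z)|\prod_{\alpha>0}|\alpha(z)|^{k_\alpha},
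\]
where $g$ is entire and satisfies \eqref{eq:PW} with $L=2$. Apply the one-variable inequality in each orthonormal coordinate in turn. With \eqref{eq:plancherel}, this gives $|\hat\phi(\lambda)|^2\le e^{4r}\|\phi\|_{L^2}^2$. By duality, \eqref{eq:PP} follows.

The quantity $\delta(x)|u_\lambda(x)|^2$ is invariant under $(x,\lambda)\mapsto(tx,\lambda/t)$. Cover the unit sphere by charts as in the proof of Theorem \ref{thm:flat}, and apply \eqref{eq:kdescent} to the multiple $u_\lambda$ of $e_\lambda$. By \eqref{eq:PP},
\[
\mathcal B_R\le C\kappa^r\max_S\mathcal B_S,
\]
where $S$ ranges over subsystems of smaller rank. By induction, $\mathcal B_S\le C\kappa^{r(r+1)/2}$ for every subsystem $S\subset R$.

Finally, cover the torus by finitely many sets $x_0+B$ and apply \eqref{eq:kdescent} to $f=E_\lambda$. This gives
\[
\delta|E_\lambda|^2\le C\kappa^{r+r(r+1)/2}=C\kappa^{r(r+3)/2}.
\]
The bound for $P_\lambda$ follows from \eqref{eq:PE}. \qed

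\end{document}
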